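\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sph}{\mathbb S^2}

\title[A power law for meanders]{A power-law lower bound for meanders on every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{meanders, critical exponent, planar maps, reflection positivity}
\subjclass[2020]{05A16, 60C05, 82B41}

\begin{document}

\begin{abstract}
Let $M_n$ be the number of meanders with $2n$ crossings, and let $R=\lim M_n^{1/n}$. Di Francesco, Golinelli and Guitter predicted that $M_n/R^n$ decays like a power of $n$. We prove a power-law lower bound on every scale: there is a constant $C$ such that each interval $[n,2n]$ contains an integer $m$ with $M_m\ge R^m m^{-C}$. It follows that $M_n=R^ne^{O(\log^2n)}$ for all $n$. The proof combines a reflection inequality, which exchanges the two curves of a meander, with a decomposition obtained from the hairy ball theorem.
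\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}
A \emph{meandric system} of size $n$ is obtained by drawing a non-crossing perfect matching of $2n$ points above a line and another one below it. It is a \emph{meander} if the arcs form a single loop. F\'eray and Th\'evenin \cite{FT} showed that a uniform meandric system has $(\kappa+o(1))n$ loops for some constant $\kappa$, and Borga, Gwynne and Park \cite{BGP} studied its large loops. These works use the independence of the two matchings. Independence is lost for meanders, and estimating their number $M_n$ is the oldest problem of the subject; see \cite{LZ,DGZZ}.

The sequence $M_n$ is supermultiplicative \cite{AP}. Hence $R=\lim M_n^{1/n}$ exists, and
\begin{equation}\label{eq:fekete}
R^ne^{-o(n)}\le M_n\le R^n .
\end{equation}
It is known that $11.380\le R\le 12.806$ \cite{AP,CDDV}, and Argunov \cite{Arg} recently showed that $M_{n+1}/M_n\to R$. Using two-dimensional quantum gravity, Di Francesco, Golinelli and Guitter \cite{DGG} conjectured that
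\begin{equation}\label{eq:conj}
M_n\sim c\,R^nn^{-\alpha},\qquad \alpha=\frac{29+\sqrt{145}}{12}\approx3.42 .
\end{equation}
See \cite{JG} for numerical work and \cite{BGS} for the conjectured scaling limit. We know of no improvement of the factor $e^{-o(n)}$ in \eqref{eq:fekete} in the literature. Our main result replaces it, on every scale, by a factor of the predicted form.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following hold for every $n\ge2$.
\begin{itemize}
\item[(i)] Some integer $m\in[n,2n]$ satisfies $R^mm^{-C}\le M_m\le R^m$.
\item[(ii)] We have $R^ne^{-C\log^2n}\le M_n\le R^n$.
\end{itemize}
\end{theorem}

We do not prove that the exponent $\alpha$ exists, and our constant $C$ is far larger than its predicted value. We also leave open whether the bound in (i) holds for all $m$.

\subsection{Reflection and balanced cuts}
We view a meander as a quadrangulation of the sphere whose edges form four trees. Orienting the trees gives a local certificate that there is no additional loop. We single out a class of discs, called \emph{sectors}, with the following property. If a sector is glued to the mirror image of another sector with the same boundary data, and the two curves exchange roles in the mirror image, then the certificate survives outside a set of bounded size. The Cauchy--Schwarz inequality then bounds the number of meanders that can be cut into sectors of given areas, in terms of meanders of twice these areas (Proposition~\ref{prop:reflection}).

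To gain from this bound, we need every sector to cover less than half of the sphere. The key step (Proposition~\ref{prop:cut}) produces such a decomposition. We move the roots of the four trees continuously over the sphere. If the decomposition did not exist, this would produce a nowhere vanishing tangent vector field.

Several ingredients have earlier sources. The quadrangulation is the square-tiled surface of \cite{DGZZ}. Our orientations and rays are variants of the $2$-orientations and separating decompositions of \cite{FOR,FFNO}, and gates and legal paths come from the theory of train tracks \cite{BH}. The gluing argument is a form of reflection positivity \cite{FILS}. Using it for lower bounds was suggested by Haagerup's inequality \cite{Haa} and by the construction of self-avoiding polygons from pairs of bridges \cite[Section~3.2]{MS}.

\subsection{Some consequences}
By \cite{GNP}, meanders of size $n$ correspond to pairs of non-crossing partitions at the maximal distance $n-1$ in the Hasse diagram of $\mathrm{NC}(n)$. Item (a) below therefore also gives the proportion of such pairs. Item (b) says that the string susceptibility exponent of meanders, defined by either an upper or a lower limit, is finite.

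\begin{corollary}
Let $C$ be as in Theorem~\ref{thm:main}, and let $M(x)=\sum_nM_nx^n$.
\begin{itemize}
\item[(a)] A uniform meandric system of size $n$ is connected with probability $(R/16)^ne^{O(\log^2n)}$.
\item[(b)] For each integer $j>C$ there is $c>0$ such that $M^{(j)}(x)\ge c\,(1-Rx)^{C-j}$ whenever $1/2\le Rx<1$.
\item[(c)] We have $M_n/M_{n-1}=R+O(n^{-1/2}\log n)$.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), divide (ii) by $\mathrm{Cat}_n^2$. For (b), keep only the term of $M^{(j)}$ given by (i) with $n=\lceil j/(1-Rx)\rceil$. For (c), insert (ii) in the inequality
\[
\Big|\frac{M_{n-1}}{M_n}-\frac1R\Big|^2\le\frac1{2(n-1)}\log\frac{(R-1)R^{n-1}}{M_n}
\]
of \cite[Section~7]{Arg}.
\end{proof}

\subsection{Meanders as quadrangulations}
In this paper, a \emph{map} is a rooted quadrangulation of the oriented sphere, possibly with multiple edges, with two colourings. Its vertices are properly coloured black and white. Its edges are red and blue, alternately around each face. Faces are called \emph{squares}, and the \emph{size} of a map is its number $N$ of squares. There are then $2N$ edges and $N+2$ vertices.

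Joining the midpoints of the blue sides of each square gives disjoint simple closed curves, the \emph{rivers}. The red sides similarly give the \emph{roads}. Conversely, every connected system of transversally crossing rivers and roads is dual to a map. In particular, $N$ is even. The four corners of a square are distinct, because any two of them are separated by the river or by the road through that square.

A \emph{meander map} has one river and one road. The number of meander maps of size $N$ lies between $M_{N/2}$ and $4M_{N/2}$.

Unless we say otherwise, the \emph{diagonal} of a square is the one joining its black corners. It divides the square into two \emph{triangles}, each with a white apex.

\subsection*{Organization of the paper}
Section~\ref{sec:few} counts maps with few curves, and Section~\ref{sec:reflection} proves the reflection inequality. That inequality requires cuts made of geodesics, and Section~\ref{sec:extremal} controls the error made when straightening a cut. The balanced cut is constructed in Section~\ref{sec:cut}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

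\subsection*{Notation}
For even $N\ge2$, set
\[
u(N)=\log\big(R^{N/2}/M_{N/2}\big),\qquad u(0)=0 .
\]
The function $u$ is non-negative and subadditive, and $u(N)=o(N)$.

A \emph{weighted map} $(Q,w)$ is a map with a weight in $[0,1]$ on each square. For a set $\cA$ of weighted maps of size $N$, put
\[
Z(\cA)=R^{-N/2}\sum_Q\mathrm{Leb}\{w:(Q,w)\in\cA\}.
\]
The set of all weighted meander maps of size $N$ has $Z\ge e^{-u(N)}$. Our sets of weights are finite unions of polytopes. We always discard the null set on which two distinct sets of squares have the same total weight. The constant $C$ may change from line to line, and no implied constant depends on $N$ or on the map.

\section{Maps with few curves}\label{sec:few}

We first compare maps with few curves to meanders. We then give a local condition ensuring that a map has few curves.

\subsection{Merging and splitting}

\begin{lemma}\label{lem:merge}
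If all maps in $\cA$ have size $N$ and at most $\ell$ curves, then $Z(\cA)\le N^{C\ell}e^{-u(N)}$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Suppose that there are at least two rivers. By connectedness, some road has two consecutive crossings on distinct rivers. In a face of the curve system adjacent to this road arc, cut the two neighbouring river arcs and reconnect them in the other planar way. This merges two rivers, keeps the system connected and creates no crossing. There are at most $N^C$ ways to undo the operation. Repeat it, for rivers and then for roads, until a meander map is obtained.
\end{proof}

Given a set of marked edges, the \emph{blocks} of a map are the classes of squares that are connected across unmarked edges.

\begin{lemma}\label{lem:split}
Let $\ell\le N$. Suppose that each map in $\cA\neq\emptyset$ has size $N$, has at most $\ell$ curves, and is given at most $\ell$ marked edges. Then for one of these maps, with block sizes $n_1,n_2,\dots$, there are even integers $m_i\ge n_i$ such that $\sum m_i\le N+2\ell$ and
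\[
Z(\cA)\le N^{C\ell}\exp\Big(-\sum_iu(m_i)\Big),
\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
Cut the curves wherever they pass from one block to another. Each block becomes a connected plane graph with loose ends, and there are at most $2\ell$ ends in total. Each face of such a graph contains an even number of river ends and an even number of road ends, since the missing portions of the curves pair them up.

In each face, join the river ends in consecutive pairs, close to the boundary. Then join the road ends in consecutive pairs, farther from the boundary. This creates at most one crossing per road end. The blocks become maps of sizes $m_i$, with at most $2\ell$ curves altogether. The original map is recovered from them in at most $N^{C\ell}$ ways. There are at most $N^{C\ell}$ sequences $(m_i)$, so Lemma~\ref{lem:merge} gives the result.
\end{proof}

\begin{lemma}\label{lem:apriori}
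The function $u(N)-N^{2/3}$ is not bounded below.
\end{lemma}

\begin{proof}
A planar graph with $N$ vertices has a set of at most $3\sqrt N$ vertices whose removal leaves components of size at most $2N/3$ \cite{LT}. Apply this to the dual of a meander map, and use Lemma~\ref{lem:split} with $\ell=12\sqrt N$. For large $N$ we get $O(\sqrt N)$ even integers $m_i\le0.7N$ such that
\[
\sum m_i\ge N,\qquad u(N)\ge\sum u(m_i)-C\sqrt N\log N .
\]
Suppose that $u(m)\ge m^{2/3}-B+1$ for all $m$, with $B>0$. Fix a large $N_1$ and put $\varepsilon=1/N_1$. Then $u(m)\ge\varepsilon m+m^{2/3}-B$ for $m\le N_1$. Since $\sum m_i^{2/3}\ge1.1N^{2/3}$, the displayed inequality extends this bound to all $m$ by induction. This contradicts $u(N)=o(N)$.
\end{proof}

\subsection{Frames}

\begin{definition}
A \emph{$K$-frame} of a map consists of an orientation of its edges and a connected subgraph $P$ with between $1$ and $K$ edges, called the \emph{pole}. We require that every vertex outside $P$ has an outgoing red edge and an outgoing blue edge. A vertex is \emph{regular} if it lies outside $P$ and has exactly two outgoing edges.
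\end{definition}

Since $\sum_x(\mathrm{outdeg}(x)-2)=-4$, all outdegrees are $O(K)$ and only $O(K)$ vertices are not regular.

\begin{lemma}\label{lem:frame}
A map of size $N$ that has a $K$-frame has at most $K$ curves, and at most $N^{O(1)}$ different $K$-frames, where the exponent depends on $K$. In a meander map, the red edges form two trees, each containing one side of every square, and the same holds for the blue edges.
\end{lemma}

\begin{proof}
Fix a river, and let $X$ be the union of the vertices, edges and squares lying entirely on one side of it. This complex is a deformation retract of a disc. Each square of $X$ has two blue sides, and each blue edge of $X$ borders two squares of $X$. By Euler's formula, $X$ thus has one more vertex than it has red edges. If there is only one river, then $X$ has no square and no blue edge, so it is a red tree.

In general, the count shows that some vertex of $X$ has no outgoing red edge, so $X$ meets $P$. This holds on both sides, so the river crosses an edge of $P$. The same applies to roads. Hence there are at most $K$ curves.

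The red subgraph has one face for each river, so it becomes a forest after at most $K$ edges are removed. An orientation of a forest is determined by its outdegrees, and all but $O(K)$ red outdegrees equal $1$. The same holds for blue edges, and the bound on the number of frames follows.
\end{proof}

\section{The reflection inequality}\label{sec:reflection}

The aim of this section is Proposition~\ref{prop:reflection}. All its definitions and results remain valid with black and white exchanged.

\subsection{Legal paths}
Fix a map $Q$ with a frame. Cutting the sphere along $P$ produces closed discs, which we call \emph{sheets}. A vertex of $P$ may give several boundary vertices of sheets, and these are regarded as distinct.

At a black vertex of a sheet, the outgoing edges divide the incident diagonals into groups, called \emph{gates}. A path of diagonals in a sheet is \emph{legal} if it enters and leaves each intermediate vertex through different gates. Equivalently, each angle that it forms inside the sheet contains an outgoing edge. There are two such angles at an interior vertex and one at a boundary vertex.

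\begin{lemma}\label{lem:legal}
\begin{itemize}
\item[(a)] A legal path does not visit a vertex of its sheet twice.
\item[(b)] All legal paths from $x$ to $x'$ leave $x$ through the same gate.
\item[(c)] Let $\pi$ and $\beta$ be legal paths, such that $\beta$ has the same ends as a subpath $\alpha$ of $\pi$. Replacing $\alpha$ by $\beta$ gives a legal path. Moreover, $\beta$ meets $\pi$ only at vertices of $\alpha$, and visits them in the same order.
\end{itemize}
\end{lemma}

\begin{proof}
If (a) fails, a shortest closed subpath bounds a disc in the sheet. Say that this disc has $\ell$ boundary diagonals, and contains $v$ interior vertices, $e$ edges of $Q$ and $s$ whole squares. Then $2e=4s+2\ell$, and Euler's formula reads $v-e+s+\ell=1$. Thus $e=2v+\ell-2$. But each interior vertex has at least two outgoing edges, and all boundary vertices except possibly one have an outgoing edge in the disc. So $e\ge2v+\ell-1$, a contradiction.

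Two legal paths leaving $x$ through different gates form a single legal path, so (a) implies (b). By (b), the replacement in (c) is legal. By (a), $\beta$ then avoids the rest of $\pi$. Applying this to the initial segments of $\beta$ gives the statement about the order.
\end{proof}

The weight of a path is the total weight of the squares whose diagonals it uses. A \emph{geodesic} is a legal path through regular vertices that has minimal weight among all such paths with the same ends. It is determined by its ends.

\subsection{Cuts and sectors}

\begin{definition}
A \emph{cut} is a connected graph $\Gamma\supseteq P$, made of diagonals and of edges of $Q$, called \emph{bridges}, with the following properties.
\begin{itemize}
\item Each diagonal of $\Gamma$ separates two distinct faces of $\Gamma$.
\item The boundary of each face consists of a non-empty sequence of bridges followed by a legal path, possibly empty. Any black vertex between two successive bridges belongs to $P$.
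\end{itemize}
The faces of $\Gamma$, cut open into closed discs, are its \emph{sectors}. The \emph{area} of a sector is its number of triangles.
\end{definition}

For example, call \emph{chord} a legal path each end of which either lies on the boundary of the sheet or is joined to it by one additional bridge. A chord divides its sheet into discs, each bounded by one subpath of the chord and one arc of the boundary. Together with $P$, it is therefore a cut.

A vertex of a cut $\Gamma$ is \emph{special} if it is not regular or lies on a bridge. Every corner of $\Gamma$ between two diagonals contains an outgoing edge. Hence a non-special vertex has degree $2$ in $\Gamma$, with one outgoing edge on each side. If there are $O(1)$ bridges, then there are $O(1)$ special vertices, of degree $O(1)$ in $\Gamma$, and $O(1)$ sectors.

A \emph{pinning} of $\Gamma$ is a list of vertices of $\Gamma$, called \emph{pins}, that includes the special vertices and their neighbours in $\Gamma$. The pins divide $\Gamma$ into \emph{arcs}. An arc is \emph{long} if it has at least two diagonals, in which case none of its vertices is special. A pinned cut is \emph{taut} if all its long arcs are geodesics.

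\begin{lemma}\label{lem:straighten}
Replacing each long arc of a pinned cut by the geodesic with the same ends gives a taut cut. The only triangles that change sector are those enclosed between an arc and its geodesic.
\end{lemma}

\begin{proof}
We replace the arcs one at a time. Let $\beta$ be the geodesic with the same ends as a long arc $\alpha$. Let $D$ be one of the two sectors adjacent to $\alpha$. Every regular black vertex of $\partial D$ lies on the legal path bounding $D$. By Lemma~\ref{lem:legal}(c), $\beta$ can meet $\partial D$ only on $\alpha$. So each excursion of $\beta$ away from $\alpha$ cuts a disc off one of the two sectors, and the replacement transfers that disc to the other one. The two new boundary paths are legal, again by Lemma~\ref{lem:legal}(c).
\end{proof}

\subsection{Doubling a sector}
From now on, pinned cuts have $O(1)$ bridges and pins. The \emph{pattern} of such a cut consists of:
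\begin{itemize}
\item $\Gamma$ as a rooted plane graph, with its bridges, their colours and the list of pins;
\item the areas $a_1,\dots,a_r$ of the sectors, which sum to $2N$;
\item for each corner at a special vertex, the set of colours of the outgoing edges in that corner.
\end{itemize}
There are $N^{O(1)}$ patterns.

The \emph{label} of a sector records the remaining boundary data. For each boundary diagonal, it gives the weight of its square and says which side of the adjacent triangle is red. For each non-special boundary vertex, it gives the colour of the outgoing edge in the sector.

Let $D$ and $D'$ be the $i$-th sectors of two cuts with the same pattern, possibly in different maps. Assume that they have the same label. We construct their \emph{double} in two steps.

First, each white vertex of $\partial D$ lies between two bridges. We make it an interior vertex by adding one triangle if these bridges have different colours, and two triangles otherwise. We do the same for $D'$. Both discs are now bounded by diagonals only.

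Second, we exchange red and blue in $D'$, and glue $D$ to the mirror image of $D'$ along their boundaries. The common boundary is the \emph{seam}. Since the labels agree, colours alternate around each square of the seam, and the two halves of a square carry the same weight. New squares get arbitrary weights and new edges get arbitrary directions. The result is a weighted map. Its size $m_i$ depends only on the pattern, and $a_i\le m_i\le a_i+O(1)$.

The bridges of $D$ and $D'$ and the new edges form a connected graph, which we take as the pole. This gives an $O(1)$-frame of the double. Indeed, a vertex of the seam outside the pole has an outgoing edge in $D$, and one of the same colour in $D'$. After the exchange of colours it has one of each colour. Lemmas~\ref{lem:merge} and~\ref{lem:frame} now show that any set $\cA_i$ of such doubles satisfies
\begin{equation}\label{eq:double}
Z(\cA_i)\le N^{O(1)}e^{-u(m_i)}\le N^{O(1)} .
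\end{equation}

\begin{proposition}\label{prop:reflection}
Let $\cA$ be a set of weighted maps of size $N$, endowed with frames and taut cuts that all have the same pattern. Let $\cA_i$ be the set of all doubles formed from their $i$-th sectors. Then
\[
Z(\cA)\le N^{O(1)}\prod_{i=1}^rZ(\cA_i)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $\Psi_i(\xi_i)$ be the volume of the set of $i$-th sectors with label $\xi_i$. Here we use counting measure for discrete data and Lebesgue measure for weights. Each entry of a label concerns exactly two sectors, and its values on the two sides determine each other. So the labels are subfamilies of a common family of variables $\xi$, and each variable occurs in exactly two of them. A weighted map is determined by its sectors and its root. Hence
\[
R^{N/2}Z(\cA)\le4N\int\prod_i\Psi_i(\xi_i)\,d\xi\le4N\prod_i\Big(\int\Psi_i(\xi_i)^2\,d\xi_i\Big)^{1/2}.
\]
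The last step is the Cauchy--Schwarz inequality, applied to one variable at a time; see \cite{Fin}.

The integral $\int\Psi_i^2$ is the volume of the set of pairs $(D,D')$ with equal labels. Since $\sum m_i=2N+O(1)$, it suffices to show that a given weighted map is the double of at most $N^{O(1)}$ such pairs.

By Lemma~\ref{lem:frame}, there are $N^{O(1)}$ choices for the frame of the double. There are also $N^{O(1)}$ choices for the positions of the pins, and for the diagonals of the seam that do not belong to long arcs. We claim that each long arc $\alpha$ of the seam is a geodesic of the double. The seam is then determined, and the proposition follows.

The vertices of $\alpha$ are regular in the double. Let $\beta$ be the geodesic of the double with the same ends. The part of the seam outside the pole is a legal path. By Lemma~\ref{lem:legal}(c), $\beta$ meets the seam only at vertices of $\alpha$, in order. Each excursion of $\beta$ away from $\alpha$ thus lies in $D$ or in $D'$, and is a legal path through regular vertices in the map containing that sector. In that map, $\alpha$ is a geodesic. By Lemma~\ref{lem:legal}(c), the excursion is therefore strictly heavier than the part of $\alpha$ that it bypasses. As $\beta$ has minimal weight, it has no excursion.
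\end{proof}

\section{Extremal paths and geodesics}\label{sec:extremal}

The cuts of Section~\ref{sec:cut} follow paths that always use the rightmost diagonal of a gate. We show here that maps in which such paths are poorly approximated by geodesics satisfy a strong counting bound.

\subsection{Rays}
Traverse an edge $e$ from black to white, and let $\rho(e)$ be the square on its left. We call $e$ an \emph{entry} of $\rho(e)$ and an \emph{exit} of the square on its right. Each square has two opposite entries and two opposite exits. These notions do not depend on the frame.

Given a frame, the \emph{successor} of $e$ is the exit of $\rho(e)$ that contains the head of $e$. A \emph{ray} is a sequence of edges, each the successor of the previous one, such that none except possibly the last belongs to $P$. We draw it as a curve crossing these edges, so that black ends are on its left and white ends on its right.

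When the head of $e$ is white, the successor has the same white end, and the black end moves along the diagonal of $\rho(e)$. When the head is black, the white end moves along the white diagonal. The two resulting paths are the \emph{black trace} and the \emph{white trace} of the ray.

\begin{lemma}\label{lem:ray}
The black trace of a ray is legal. It remains legal when preceded by the diagonal of the square of which the first edge is an exit. Any legal path between two vertices of the black trace stays weakly on its left. The same holds for the white trace, with right in place of left.
\end{lemma}

\begin{proof}
The ray turns around a black vertex $x$ until it crosses an edge $e$ directed out of $x$. The trace then leaves $x$ along the diagonal that immediately follows $e$. So it changes gate, and uses the rightmost diagonal of the new gate. By Lemma~\ref{lem:legal}(b) and (c), another legal path between vertices of the trace can only branch off to the left. The white case is symmetric.
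\end{proof}

By Lemma~\ref{lem:legal}(a), a ray never repeats an edge.

A path is \emph{extremal} if its vertices are regular and it is the black trace of a ray whose white ends are either all outside $P$ or all equal. Subpaths of extremal paths are extremal. The \emph{thickness} of an extremal path is its number of diagonals plus the number of triangles enclosed between it and the geodesic with the same ends.

\subsection{Rough maps}
Fix an integer $k\ge2$ and a number $\delta>0$. A weighted meander map of size $N$ is \emph{rough} if, for some $12$-frame, it has an extremal path made of $k$ consecutive subpaths, each of thickness at least $\delta N$.

\begin{proposition}\label{prop:rough}
Let $N$ be large, and let $\cA$ be the set of rough maps of size $N$. If $Z(\cA)>0$, there are even integers $m_1,\dots,m_{k-1}\ge\delta N/3$ with sum at most $5N$ such that
\[
Z(\cA)\le N^{O(1)}\exp\Big(-\frac14\sum_ju(m_j)\Big).
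\]
The implied constant depends on $k$.
\end{proposition}

\begin{proof}
We double twice, first along the black trace and then along the white trace. The resulting map will have large blocks separated by cycles of length four.

\emph{First doubling.} Let $x_0,\dots,x_k$ be the ends of the $k$ subpaths, and let $\gamma$ be a ray as in the definition of the extremal path. If the white ends of $\gamma$ lie outside $P$, prolong it up to the first edge that has an end in $P$. Let $y$ be the square of which the first edge of $\gamma$ is an exit. Start a second ray at the other exit of $y$, and stop it at its first edge that has an end in $P$.

The two black traces and the diagonal of $y$ form a legal path. If an end of this path is not in $P$, add the last edge of the corresponding ray as a bridge. This gives a chord, and hence a cut. Take as pins $x_0,\dots,x_{k-1}$, the black corners of $y$, the special vertices and their neighbours. The first $k-1$ subpaths are then arcs. Straighten the cut by Lemma~\ref{lem:straighten}.

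Let $D$ be the sector on the right of the black trace of $\gamma$. By Lemma~\ref{lem:ray}, straightening along this trace only enlarges $D$. The discs removed from $D$ along the other trace contain no black end of $\gamma$. So $D$ contains $\gamma$ and its white trace. For $0\le j\le k-1$, let $g_j$ be the edge of $\gamma$ that is directed out of $x_j$.

A subpath with a single diagonal is not a long arc, but the proof of Lemma~\ref{lem:straighten} applies to it because its ends are not special. We replace it by its geodesic too. Thus, for each $1\le j\le k-1$, the sector $D$ contains the set $B_j$ of triangles between the $j$-th subpath and its geodesic.

Restrict to the pattern with the largest contribution, and let $\cB$ be the set of doubles of the sectors $D$. Proposition~\ref{prop:reflection}, with \eqref{eq:double} for the other sectors, gives
\[
Z(\cA)\le N^{O(1)}Z(\cB)^{1/2}.
\]

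\emph{Second doubling.} Consider the double of $D$ and $D'$, and use primes for objects coming from $D'$. The pins $x_j$ and $x_j'$ are identified, as are the diagonals of $y$ and $y'$. The white traces of $\gamma$ and $\gamma'$, joined by the white diagonal of this common square, form a legal white path. Each of its ends lies in the pole of the double, or is joined to it by the last edge of a ray. We thus obtain a white chord.

Let $E$ be the sector of this white cut that contains $\gamma$. It has the vertices $x_0,\dots,x_{k-1}$ in its interior, so it contains the edges $g_j$ and $g_j'$. It also contains the squares of the first $k-1$ subpaths. Finally, it contains each $B_j$: the white vertices of $B_j$ lie on the left of the black trace, so they are not on the white chord.

Pin the white ends of all the $g_j$ and $g_j'$, together with the special vertices and their neighbours. Also pin both ends of the central white diagonal, and straighten. By Lemma~\ref{lem:ray}, this only enlarges $E$. Restrict again to the pattern with the largest contribution. The set $\cC$ of doubles of the sectors $E$ satisfies
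\[
Z(\cB)\le N^{O(1)}Z(\cC)^{1/2}.
\]

\emph{Splitting.} The maps in $\cC$ have size at most $4N+O(1)$, and they have $O(1)$ curves. For each $j$, the edges $g_j,g_j'$ and their two counterparts in the other half form a cycle of length four. Mark these at most $4k$ edges.

The ray $\gamma$ crosses the $j$-th cycle exactly once, at $g_j$. Its portions between $g_{j-1}$ and $g_j$, for $1\le j\le k-1$, therefore lie in distinct blocks. The $j$-th of these blocks contains the squares of the $j$-th subpath. It also contains the squares meeting $B_j$, which are connected to the former across unmarked edges. Its size is thus at least a third of the thickness of that subpath. Applying Lemma~\ref{lem:split} to $\cC$, and using $u\ge0$ for the other blocks, completes the proof.
\end{proof}

\section{A balanced cut}\label{sec:cut}

This section contains the topological part of the argument. All implied constants in it are absolute. A sector is a \emph{fan} if all its triangles have the same apex and have their diagonals in the cut.

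\begin{proposition}\label{prop:cut}
Every meander map of sufficiently large size $N$ has a $12$-frame and a pinned cut with $O(1)$ bridges and pins such that
\begin{itemize}
\item every long arc is extremal;
\item every sector is a fan or has area less than $0.9N$.
\end{itemize}
\end{proposition}

Recall that the total area is $2N$. We fix a meander map drawn on $\Sph$, and identify each square with the unit square.

\subsection{A family of frames indexed by the sphere}
For each cell $c$ of the map (vertex, edge or square), choose a closed square $\rho_c$ containing $c$. A point $p\in\Sph$ has coordinates $b_c(p)$ in the barycentric subdivision. At most three of them are non-zero, and the corresponding cells share a vertex. For a vertex $x$, put $\sigma_x(p)=\sum_{c:\,x\in\rho_c}b_c(p)$.

For each $c$ with $b_c>0$ and each corner $x$ of $\rho_c$ with $\sigma_x\ge3/4$, consider the closed arc of $\partial\rho_c$ with centre $x$ and radius
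\[
2\min(1,4b_c)\,(4\sigma_x-3).
\]
Let $H(p)$ be the union of these arcs. The shared vertex has $\sigma_x=1$, so $H(p)$ contains $\partial\rho_c$ whenever $b_c\ge1/4$. Some cell $c_0$ has $b_{c_0}\ge1/3$, and every $x$ with $\sigma_x\ge3/4$ is a corner of $\rho_{c_0}$. Hence $H(p)$ is connected.

The set $H(p)$ meets the interior of at most $12$ edges. In each edge it occupies two segments, possibly trivial, one at each end. Their lengths are continuous in $p$. We call their inner endpoints \emph{tips}. Let $P(p)$ be the union of the edges contained in $H(p)$. It is connected, and it contains every vertex of $H(p)$.

Let $T$ be one of the four trees of Lemma~\ref{lem:frame}. Fix a corner $r_{c,T}$ of $\rho_c$ in $T$, and define, for vertices $x$ of $T$,
\[
h_T(x)=\min_{c:\,b_c>1/4}\Big(\frac1{b_c-1/4}+d_T(x,r_{c,T})\Big).
\]
This function is continuous in $p$ and $1$-Lipschitz on $T$. For an edge $e$ of $T$ with black end $x$ and white end $f$, set
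\[
t_p(e)=\tfrac12\big(1+h_T(x)-h_T(f)\big)\in[0,1].
\]
Direct $e$ from black to white if $t_p(e)>0$, and from white to black otherwise.

Each vertex of $T$ has a neighbour in $T$ at which $h_T$ is smaller by exactly $1$, except possibly the at most three vertices $r_{c,T}$ with $b_c>1/4$. These lie in $P(p)$. So we have defined a $12$-frame with pole $P(p)$. Moreover, at most two edges of each tree have $0<t_p(e)<1$.

\subsection{Leaves}
Parametrize each edge by $[0,1]$ from black to white. Let $s\in(0,1)$ be a point of an edge $e$, and write $t=t_p(e)$. We join $s$ by a straight segment to a point of an exit of $\rho(e)$, as follows.
\begin{itemize}
\item If $s<1-t$, we use the point $s/(3(1-t))$ of the exit that shares the black end of $e$.
\item If $s>1-t$, we use the point $1-(1-s)/(3t)$ of the exit that shares the white end of $e$.
\end{itemize}
These segments are pairwise disjoint inside each square, and lie in the two thirds of the square adjacent to its entries. We also draw in each square the \emph{central segment}, which joins the midpoints of its exits.

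The \emph{leaf} $\lambda_y(p)$ of a square $y$ is its central segment, prolonged at both ends by the above rule until it meets $H(p)$. If it meets a tip or a point $1-t_p(e)$, we stop it and call it \emph{unstable}. Otherwise it is \emph{stable}. Distinct leaves are disjoint, so only $O(1)$ of them are unstable.

Along either half of a leaf, the black end of the crossed edge moves only after an edge with $t_p(e)>0$, and such an edge is directed out of its black end. As in Lemma~\ref{lem:ray}, the black ends along the two halves, joined by the diagonal of $y$, form a legal path $\pi_y$. Also, a leaf cannot make a full turn around a black vertex, since that vertex has an edge in $P(p)$ or an edge with $t_p(e)=1$. By Lemma~\ref{lem:legal}(a), each half of a leaf therefore crosses each edge at most once.

Consequently, a stable leaf is a simple arc with both ends on the connected set $H(p)$. It divides one component of $\Sph\setminus H(p)$ into two open discs, which we call its \emph{sides}.

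The quantity $1-s$ is divided by at most $3$ at each step. So leaves stay at a distance from the white vertices that is bounded below uniformly in $p$. Choose in each triangle a point closer to its apex than this bound. The \emph{area} of a side is the number of chosen points that it contains. A stable leaf is \emph{bisecting} if both its sides have area at least $0.9N$.

\begin{lemma}\label{lem:hairy}
For $N\ge4$, there is a point $p\in\Sph$ for which no leaf is bisecting.
\end{lemma}

\begin{proof}
Let $U_y$ be the set of points $p$ such that $\lambda_y(p)$ is bisecting. A stable leaf remains stable and moves continuously when $p$ is perturbed. A compact path avoiding $H(p)\cup\lambda_y(p)$ still avoids this set after a small perturbation. Hence $U_y$ is open. Suppose that these sets cover $\Sph$.

For a given $p$, all bisecting leaves lie in the same component of $\Sph\setminus H(p)$. No three of their sides are pairwise disjoint, because $2.7N>2N$. So these leaves are linearly ordered. There are exactly two ways of naming their sides $L_y$ and $L_y'$ so that the $L_y$ are nested, and the $L'_y$ are then nested as well. On $U_y\cap U_{y'}$, the relation of being nested is locally constant. The namings thus form a double cover of $\Sph$, which is trivial. Choose one of its two sections.

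Fix two points in the middle third of each square $y$, one on each side of the central segment. For $p\in U_y$, let $q_y$ be the one in $L_y$ and $q'_y$ the one in $L'_y$. They are locally constant in $p$.

Let $\nu(p)$ be the point with barycentric coordinates proportional to $\max(b_c(p)-1/4,0)$. The map $\nu$ is continuous and homotopic to the identity. The point $\nu(p)$ lies in a closed square whose boundary is contained in $H(p)$. Since a square has area $2$, this point is in no side of a bisecting leaf.

Identify $\Sph$ with the round sphere. For distinct points $q,q'\ne\nu(p)$, let $v(q,q')$ be the unit tangent vector at $\nu(p)$ to the oriented circle through $\nu(p),q,q'$. For $p\in U_y$, the set $L_y\times L'_y$ is simply connected, so the angle of $v$ has a continuous real determination $\theta_y$ on it. For fixed $p$, all intersections of these sets are non-empty and connected, by nestedness. We can therefore choose the $\theta_y$ so that they agree on overlaps. They are then unique up to a common multiple of $2\pi$.

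Let $(\varphi_y)$ be a partition of unity subordinate to $(U_y)$. Let $V(p)$ be the unit tangent vector at $\nu(p)$ with angle
\[
\sum_y\varphi_y(p)\,\theta_y(q_y,q_y').
\]
It depends neither on the common multiple of $2\pi$ nor on the direction from which angles are measured. The difference $\theta_y(q_y,q'_y)-\theta_{y'}(q_{y'},q'_{y'})$ is the variation of the angle of $v$ along a path that runs first in $L_y\times L'_y$ and then in $L_{y'}\times L'_{y'}$. The same path can be used for nearby $p$. Hence $V$ is continuous.

So $\nu^*T\Sph$ has a nowhere vanishing section. As $\nu$ is homotopic to the identity, this contradicts the hairy ball theorem.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cut}}
Take $p$ as in Lemma~\ref{lem:hairy}, with its frame. For each stable leaf, choose a side of area less than $0.9N$, and call it \emph{light}.

The stable leaves divide each component of $\Sph\setminus H(p)$ into \emph{regions}, whose adjacency graph is a tree. Direct each edge of this tree away from the light side, and choose a sink, which we call the \emph{central region}. The component is then made of its central region, the leaves bounding that region, and their light sides, which are pairwise disjoint. There are $O(1)$ components, one for each sheet.

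\emph{Regions have bounded complexity.} All but $O(1)$ edges $e$ satisfy $t_p(e)\in\{0,1\}$ and have their tail outside $P$. For such an edge, all segments starting on $e$ turn around its head. If the leaf of $\rho(e)$ is stable, the region adjacent to its central segment on the side of $e$ therefore contains the tail of $e$.

It follows that all but $O(1)$ regions contain a vertex. There are at least $N-O(1)$ regions and only $N+2$ vertices, so each region contains $O(1)$ vertices. Apart from $O(1)$ exceptions, the leaves bounding a region correspond to distinct outgoing edges of its vertices. So each region is bounded by $O(1)$ leaves.

\emph{From leaves to chords.} Let $\lambda_y$ be a leaf bounding a central region, and consider the legal path $\pi_y$. Suppose that an end of $\lambda_y$ lies on an edge $e\not\subset P$, in the segment of $H(p)$ attached to the white end of $e$. In this case we add $e$ to $\pi_y$ as a bridge. In all other cases, the corresponding end of $\pi_y$ is already in $P$. We obtain a chord.

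Consider two adjacent triangles of the sheet. If they share a diagonal, then $\lambda_y$ separates their chosen points exactly when $\pi_y$ uses that diagonal. If they share an edge $e$, join their chosen points by going around the segment of $H(p)$ at the white end of $e$, if there is one. This shows that they are separated exactly when $e$ is an added bridge. Hence the triangles counted in the light side of $\lambda_y$ form a union of sectors of this chord. Each of these sectors has area less than $0.9N$.

\emph{The cut.} The remaining triangles have their chosen point in a central region. Their apex lies in that region or in $P$, so only $O(1)$ apexes occur. Let $\Gamma$ be the union of
\begin{itemize}
\item the pole and the above chords;
\item the diagonals of the remaining triangles;
\item the edges directed from white to black that lie between two remaining triangles.
\end{itemize}
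The sectors in the light sides are not subdivided, because the light sides are disjoint. The remaining triangles are grouped into fans. Each fan is bounded by two bridges and by a path of diagonals, which is legal because the inner edges of the fan are directed towards its apex. All faces of $\Gamma$ are discs, so $\Gamma$ is connected. It is therefore a cut with $O(1)$ bridges, and its sectors are as required.

It remains to choose the pins. The inner edges of a fan form a ray. The edges crossed by a half of a leaf form at most nine rays, since it follows the successor rule except at the at most eight edges with $0<t_p(e)<1$. By Lemmas~\ref{lem:legal}(a) and~\ref{lem:ray}, the traces of a ray make $O(1)$ visits to $P$ and to non-regular vertices. So, apart from $O(1)$ diagonals, the diagonals of $\Gamma$ are covered by $O(1)$ extremal paths. Pin the ends of these paths and diagonals, together with the special vertices and their neighbours. Every long arc is then extremal. \qed

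\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The previous sections combine into a recursive inequality for $u$.

\begin{proposition}\label{prop:recursion}
There are $\eta\in(0,1)$ and $C_0>0$ with the following property. For every large even $N$, there are finitely many even integers $m_i\in[\eta N,0.95N]$ and numbers $c_i>0$ such that
\[
\sum_ic_i\,(m_i/N)^{3/4}\ge1\qquad\text{and}\qquad u(N)\ge\sum_ic_i\,u(m_i)-C_0\log N .
\]
\end{proposition}

\begin{proof}
Let $J\ge1$ be an absolute bound on the number of arcs in Proposition~\ref{prop:cut}. Put $\delta=1/(100Jk)$, where $k\ge20$ is fixed and so large that
\[
\frac k8\Big(\frac\delta3\Big)^{3/4}\ge1 .
\]
Among the weighted meander maps of size $N$, either the rough ones or the others have $Z\ge e^{-u(N)}/2$.

In the first case, apply Proposition~\ref{prop:rough}. At most nine of the integers $m_j$ exceed $N/2$, so at least $k/2$ of them lie in $[\delta N/3,N/2]$. Keep these, with $c_j=1/4$. Both inequalities hold, and we only need $\eta\le\delta/3$.

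In the second case, give each map that is not rough the cut of Proposition~\ref{prop:cut}. From each long arc, repeatedly remove the shortest initial segment of thickness at least $\delta N$. This stops after fewer than $k$ steps. The arc is thereby divided into at most $k$ subpaths of thickness less than $\delta N$, and at most $k$ single diagonals. Add their ends to the pins, and straighten the cut.

At most $Jk\delta N=0.01N$ triangles change sector. Before straightening, the cut had at most $0.01N+O(1)$ diagonals, and this bounds the area of each fan. So all sectors of the taut cut have area at most $0.91N$.

Now restrict to the pattern with the largest contribution. Proposition~\ref{prop:reflection} and \eqref{eq:double} give
\[
u(N)\ge\frac12\sum_{i=1}^ru(m_i)-O(\log N),\qquad m_i\le0.95N,\qquad\sum_{i=1}^rm_i\ge2N .
\]
Since $r=O(1)$, we may assume that $r\eta\le0.01$. Discard the $m_i$ smaller than $\eta N$, and put $c_i=1/2$ for the others. Then $\sum c_i(m_i/N)^{3/4}\ge0.995\cdot0.95^{-1/4}>1$.
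\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A=100C_0$. We claim that for every large real number $x$,
\begin{equation}\label{eq:good}
\text{some even }m\in[x,x/\eta]\text{ satisfies }u(m)\le A\log m .
\end{equation}
If this fails, there is $\varepsilon>0$ such that
\begin{equation}\label{eq:bad}
u(m)\ge A\log m+\varepsilon m^{3/4}
\end{equation}
for all even $m\in[x,x/\eta]$. Let $N>x/\eta$ be even, and assume that \eqref{eq:bad} holds on $[x,N)$. In Proposition~\ref{prop:recursion} we have $\sum c_i\ge0.95^{-3/4}>1.03$. Therefore
\[
u(N)\ge1.03A\log(\eta N)+\varepsilon N^{3/4}-C_0\log N\ge A\log N+\varepsilon N^{3/4},
\]
provided that $0.02\log x\ge1.03\log(1/\eta)$. By induction, \eqref{eq:bad} holds for all even $m\ge x$. This contradicts Lemma~\ref{lem:apriori}, and proves \eqref{eq:good}.

Let $N=2n$ be large, and take $m\in[\eta N,N]$ as in \eqref{eq:good}. Some multiple $jm$ lies in $[N,2N]$, with $j\le2/\eta$. By subadditivity, $u(jm)\le(2A/\eta)\log N$. This is (i).

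Subadditivity also gives $u(N)\le A\log N+u(N-m)$, where $N-m\le(1-\eta)N$. Iterating $O(\log N)$ times yields $u(N)=O(\log^2N)$, which is (ii). The finitely many remaining values of $n$ are covered by increasing $C$.
\end{proof}

\end{document}
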